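# Creep and freezing for a random walk in a tilted planar Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a random walk on $\mathbb Z^2$ whose potential is the discrete Gaussian free field at inverse temperature $\gamma$, tilted by a force $\lambda$. For all $\gamma,\lambda>0$, the walk satisfies a strong law of large numbers with a positive speed $v$. We show that $v=\lambda^{1+\kappa+o(1)}$ as $\lambda\to0$, where $\kappa=4\gamma^2/\pi$. This exponent does not freeze at low temperature, although that of the unbiased walk does. We also find the exponent of the time needed to travel a distance $\lambda^{-\beta}$, for every $\beta>1$. It freezes at $\kappa=1+\beta$, and beyond this value it is attained by the time spent at a single site.

## 1. Introduction and results

Let $\eta=(\eta_x)_{x\in\mathbb Z^2}$ be the discrete Gaussian free field pinned at the origin. This is the centered Gaussian field whose covariance is the Green function (expected number of visits) of simple random walk killed at $0$. Fix $\gamma>0$ and $\lambda>0$. For neighbours $x=(x_1,x_2)$ and $y=(y_1,y_2)$, put
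$$\mathsf c(x,y)=\exp\{\gamma(\eta_x+\eta_y)+\lambda(x_1+y_1)\},\qquad \mu(x)=\sum_{y\sim x}\mathsf c(x,y).$$
Given $\eta$, the discrete-time walk $X$ jumps from $x$ to $y$ with probability $\mathsf c(x,y)/\mu(x)$. We use $\mathbb P,\mathbb E$ for the environment, $P^x_\eta,E^x_\eta$ for the quenched walk started at $x$, and $\mathbf P,\mathbf E$ for the averaged walk started at $0$. Throughout,
$$\kappa=\frac{4\gamma^2}{\pi},\qquad T_n=\min\{k:X_k\cdot e_1=n\}.$$

In dimension one the free field is a Gaussian random walk, so the model is Sinai's walk [19] with a bias. A small constant force then gives zero speed [13]. For a force decaying like $x^{-\alpha}$ with $\alpha<1/2$, Gallesco, Popov and Schütz [10] showed that the particle is held by a trap whose position is deterministic to leading order. We consider the same competition between a weak force and a free field in the plane, where the walk can go around barriers and hitting times have no explicit formula.

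In physics, the planar model describes the thermally activated motion, or *creep*, of a vortex or a dislocation in a disordered medium. Anomalous diffusion at $\lambda=0$ was predicted in [5], and the freezing of its exponent in [6]. Biskup, Ding and Goswami [4] proved that the unbiased walk is recurrent and that its quenched mean exit time from a box of side $n$ is $n^{\psi+o(1)}$. Here $\psi=2+\kappa$ for $\kappa\le2$ and $\psi=2\sqrt{2\kappa}$ for $\kappa\ge 2$. At high temperature, and for closely related unbiased models, Ding and Wang [8] proved tightness, and Armstrong, Bou-Rabee and Kuusi [1] obtained a scaling limit. As far as we know, even the existence of the speed was open for $\lambda>0$.

Our main result is the following.

**Theorem 1.1.** *For all $\gamma,\lambda>0$ there is a deterministic $v(\gamma,\lambda)>0$ such that*
$$\lim_{k\to\infty}\frac{X_k}{k}=v(\gamma,\lambda)\,e_1\qquad\mathbf P\text{-a.s.}$$
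*Moreover, for every $\gamma>0$,*
$$\lim_{\lambda\to0}\frac{\ln v(\gamma,\lambda)}{\ln\lambda}=1+\kappa.$$

Thus the linear mobility vanishes at every temperature, unlike in uniformly elliptic media with finite range of dependence [11].

The force is first felt at distance $1/\lambda$, which the unbiased walk covers in time about $\lambda^{-\psi}$. This suggests $v\approx\lambda^{\psi-1}$, which by Theorem 1.1 is wrong when $\kappa>2$. The reason is that the speed is set by traps that the walk meets only much later. The second theorem describes this crossover.

**Theorem 1.2.** *Let $\gamma>0$, $\beta>1$ and $n=\lceil\lambda^{-\beta}\rceil$. As $\lambda\to0$, in $\mathbf P$-probability,*
$$\frac{\ln T_n}{\ln(1/\lambda)}\longrightarrow\theta:=\begin{cases}1+\beta+\kappa,&\kappa\le1+\beta,\\ 2\sqrt{\kappa(1+\beta)},&\kappa\ge1+\beta.\end{cases}$$
*If $\kappa\ge1+\beta$, the same limit holds with $T_n$ replaced by the largest number of visits to a single site before $T_n$.*

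Castillo and Le Doussal [6] derived both exponents by physical arguments for log-correlated potentials on the line, using the formula for the velocity in [14]. Our theorems prove them in the plane. Theorem 1.2 concerns a force of order $n^{-\alpha}$ acting over a distance $n$, with $\alpha=1/\beta$, which is the scaling studied in [10]. We treat only forces along a coordinate axis, and we do not identify the subpolynomial corrections.

The only input from [4] is a bound on point-to-point resistances. We bound the Dirichlet energy of the square root of the Green function, in the spirit of Ledrappier's comparison of entropy and spectral gap [15]. This limits the number of boxes that the walk visits. It also shows that the walk does not avoid traps: in a typical visited box, the Green function stays large whatever is done to the conductances inside. A Gaussian shift then gives the exponents. The long-range correlations prevent the usual regeneration argument, used for instance in [9]. We obtain the law of large numbers by an absolute continuity argument related to [12, 18].

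Section 2 collects notation and known facts, and Section 3 contains the estimates on the environment. The theorems are proved in Sections 4 and 5.

## 2. Notations and auxiliary facts

We write $|x|$ for the sup norm and $B(r)=\{x\in\mathbb Z^2:|x|\le r\}$. The oscillation $\operatorname{osc}$ of a function is its maximum minus its minimum. An *animal* is a finite connected subset of $\mathbb Z^2$ containing $0$. Standard facts on the free field and on networks can be found in [3, 16].

**Proposition 2.1** ([4, Theorem 1.4]). *Let $R_N(x,y)$ be the effective resistance in $B(N)$ for the conductances $e^{\gamma(\eta_u+\eta_{u'})}$. There is $C=C(\gamma)$ such that, for $N\ge2$, $x,y\in B(N)$ and $t\ge0$,*
$$\mathbb P\big[R_N(x,y)\ge Ce^{Ct\sqrt{\ln N}}\big]\le Ce^{-t^2}\ln N.$$

**Fine and coarse fields.** The increments of $\eta$ are stationary, with spectral density $1/(1-\hat p(k))$ on $[-\pi,\pi]^2$, where $\hat p(k)=(\cos k_1+\cos k_2)/2$. For $x\ne y$ we have $\operatorname{Var}(\eta_x-\eta_y)=\frac4\pi\ln|x-y|+O(1)$.

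We split $\eta$ by the polynomial method of [2]. For an integer $m\ge2$, let $F_m$ be the polynomial of degree $3m-3$ given by
$$F_m(\cos t)=\Big(\frac{\sin(mt/2)}{m\sin(t/2)}\Big)^6.$$
On $[-1,1]$ it takes values in $[0,1]$. Moreover,
$$F_m(\hat p(k))\le C(1+m|k|)^{-6},\qquad 1-F_m(\hat p(k))\le Cm^2|k|^2.$$

Let $\varphi$ and $\zeta$ be independent centered Gaussian fields. The *fine field* $\varphi$ is stationary with spectral density $(1-F_m(\hat p))/(1-\hat p)$. The *coarse field* $\zeta$ has $\zeta_0=0$ and stationary increments with spectral density $F_m(\hat p)/(1-\hat p)$. Then $\varphi+\zeta-\varphi_0$ has the law of $\eta$. Adding a constant does not change the walk, so from now on we take $\eta=\varphi+\zeta$.

The density of $\varphi$ is a trigonometric polynomial of degree less than $3m$. Hence its restrictions to sets at mutual distance at least $3m$ are independent. Integrating the densities gives
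$$\operatorname{Var}(\zeta_x-\zeta_y)\le C\Big(1+\ln^+\frac{|x-y|}m\Big),\qquad \operatorname{Cov}(\varphi_x,\varphi_y)=\frac2\pi\ln^+\frac m{1\vee|x-y|}+O(1),\tag{2.1}$$
with absolute constants.

Put $\mathsf c^\varphi(x,y)=e^{\gamma(\varphi_x+\varphi_y)}$. By (2.1), for every edge and $0<q\le1$,
$$\mathbb E\,\mathsf c^\varphi(x,y)^q\asymp m^{\kappa q^2}.\tag{2.2}$$

For $t\ge1$, a union bound gives $|\varphi_0|+\max_{B(m)}|\zeta|\le Ct\sqrt{\ln m}$ outside an event of probability $Ce^{-t^2}$. Proposition 2.1 therefore shows that the resistance $R^\varphi$ between two given points of $B(m)$, for the conductances $\mathsf c^\varphi$ in that box, satisfies
$$\mathbb P\big[R^\varphi\ge e^{C_1t\sqrt{\ln m}}\big]\le C_1e^{-t^2}\ln m,\qquad t\ge1,\quad C_1=C_1(\gamma).\tag{2.3}$$
By symmetry the same holds for the conductances $1/\mathsf c^\varphi$.

We also use the Cameron–Martin formula. If $Z$ is a finite linear combination of values of $\varphi$, and $\varphi'_y=\varphi_y+\operatorname{Cov}(Z,\varphi_y)$, then for $F\ge0$,
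$$\mathbb E[e^ZF(\varphi)]=\mathbb Ee^Z\;\mathbb EF(\varphi'),\qquad \mathbb EF(\varphi)=\frac{\mathbb E[e^{-Z}F(\varphi')]}{\mathbb Ee^Z}.\tag{2.4}$$

**Cells.** Let $J$ be a large integer, $L=10Jm$ and $K=\lambda L$. For $z\in\mathbb Z^2$, define
$$Q_z=Lz+[0,L)^2,\qquad B_z(r)=Lz+B(rL),\qquad w_z=e^{2\gamma\zeta_{Lz}+2Kz_1}.$$
Unless stated otherwise, constants $C,c$ may depend on $\gamma$, on $J$, on fixed exponents such as $\varepsilon$, and on an upper bound for $K$. They do not depend otherwise on $m$ or $\lambda$.

**Networks.** Let $\mathcal E(f,f')=\sum_e\mathsf c(e)\nabla f(e)\nabla f'(e)$ and $\mathcal E(f)=\mathcal E(f,f)$. We write $\mathcal E_B$ for the sum over the edges in $B$.

For a finite rectangle $D$ with exit time $\tau$, let $G(x,y)$ be the expected number of visits to $y$ before $\tau$, starting from $x$, divided by $\mu(y)$. This function is symmetric. For $x\in D$, the function $h=G(x,\cdot)$ has the following properties, whatever the conductances.

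* **(G1)** $\mathcal E(h,f)=f(x)$ for every $f$ vanishing outside $D$.
* **(G2)** If $b,b'\ge0$ and $f=(h-b)^+\wedge b'$, then $\mathcal E(f)\le\mathcal E(h,f)\le b'$.
* **(G3)** Every $y$ is joined to $x$ within $\{h\ge h(y)\}$, and to infinity within $\{h\le h(y)\}$. This is the maximum principle.

Finally, reversibility gives $P_\eta^x[X_j=y]\le\mu(y)/\mu(x)$. So if $|\eta|\le M$ on $B(k+1)$, then
$$P^0_\eta\big[X_j\cdot e_1\le X_i\cdot e_1-r\text{ for some }i<j\le k\big]\le Ck^6e^{4\gamma M-2\lambda(r-1)}.\tag{2.5}$$

## 3. Technical lemmas

We prove five lemmas on the environment. Lemma 3.1 provides circuits and cutoff functions around each cell, and Lemma 3.2 controls the coarse field. The cells visited by the walk depend on the environment, so we need bounds that hold for all animals at once. These are Lemmas 3.3 and 3.4. Lemma 3.5 bounds the influence of a half-plane on the field ahead of it.

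**Lemma 3.1.** *There are random variables $\rho_z\ge1$, given by a fixed function of $\varphi$ restricted to $B_z(3)$, with the following properties.*

*(a) For any edge lengths $\ell\ge0$, there is a connected set $\mathcal C$ of edges of $B_z(2)$ that meets every path from $B_z(1)$ to $B_z(2)^c$ and satisfies*
$$\Big(\sum_{e\in\mathcal C}\ell(e)\Big)^2\le\rho_z\sum_{e\subset B_z(2)}\mathsf c^\varphi(e)\ell(e)^2.$$

*(b) There is $\chi_z:\mathbb Z^2\to[0,1]$, equal to $1$ on $B_z(1)$ and to $0$ outside $B_z(2)$, with $\sum_e\mathsf c^\varphi(\nabla\chi_z)^2\le\rho_z$.*

*(c) Given $p,\varepsilon>0$, if $J$ is large enough, then $\mathbb E\rho_z^p\le Cm^\varepsilon$ for all $m$.*

*Proof.* For $1\le j\le J$, let $\mathcal P_j$ be the set of points of $m\mathbb Z^2$ on the contour $\{|x-Lz|=L+5jm\}$. It has at most $120J$ elements. For $u\in\mathcal P_j$, let $u'$ be the next point along the contour. Let $R_u^\pm$ be the resistance between $u$ and $u'$ in $u+B(m)$ for the conductances $(\mathsf c^\varphi)^{\pm1}$. Put
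$$r^\pm=\min_j\max_{u\in\mathcal P_j}R_u^\pm,\qquad\Delta=\max_{e\subset B_z(3)}|\nabla\varphi(e)|,\qquad\rho_z=49(120J)^2e^{2\gamma\Delta}\max(1,r^+,r^-).$$

The $\ell$-distance from $u$ inside $u+B(m)$ has gradient at most $\ell$. By Dirichlet's principle, the square of its value at $u'$ is at most $R_u^\pm\sum(\mathsf c^\varphi)^{\pm1}\ell^2$. Concatenate shortest paths along the best contour. The result is a closed path $\mathcal C$ that winds around $B_z(1)$ and satisfies
$$\Big(\sum_{\mathcal C}\ell\Big)^2\le(120J)^2r^\pm\sum_{e\subset B_z(2)}(\mathsf c^\varphi)^{\pm1}\ell^2.\tag{3.1}$$
The plus sign gives (a).

Part (b) follows by approximate planar duality, as in [4]. Let $\chi_z$ be the function of least energy with the required boundary values, and let $i=\mathsf c^\varphi|\nabla\chi_z|$. Its energy $I=\sum i^2/\mathsf c^\varphi$ is also the total current. Let $\ell(e)$ be the sum of $i$ over the seven edges that share a vertex with $e$, including $e$ itself. Then
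$$\sum_{e\subset B_z(2)}\ell^2/\mathsf c^\varphi\le49e^{2\gamma\Delta}I.$$
Take $\mathcal C$ from (3.1) with the minus sign. The edges touching $\mathcal C$ form a cutset, so $I\le\sum_{\mathcal C}\ell$. Hence $I^2\le\rho_zI$.

For (c), note that boxes belonging to different contours are at distance at least $3m$. By independence and (2.3),
$$\mathbb P[r^\pm\ge e^{C_1t\sqrt{\ln m}}]\le(120JC_1e^{-t^2}\ln m)^J.$$
Integration gives $\mathbb E(r^\pm)^{2p}\le m^{C_1^2p^2/J+o(1)}$. The variable $\Delta$ is the largest modulus of $Cm^2$ Gaussian variables of bounded variance, so $\mathbb Ee^{4\gamma p\Delta}=m^{o(1)}$. The Cauchy–Schwarz inequality finishes the proof. $\square$

**Lemma 3.2.** *Let $\omega_z=\operatorname{osc}_{B_z(7)}\zeta$. There is $C=C(J)$ such that, for every finite set $S$ and $t\ge0$,*
$$\mathbb E\exp\Big\{t\sum_{z\in S}\omega_z\Big\}\le e^{C(t+t^2)|S|}.$$

*Proof.* On an interval of length $14L$ we have $\max f^2\le C(L^{-1}\sum f^2+L\sum(\nabla f)^2)$. Apply this in each coordinate to $\zeta$ minus its mean over $B_z(7)$, and then use Poincaré's inequality. This gives
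$$\omega_z\le C\|V\|_{\ell^2(B_z(7))},\qquad V=(\nabla_1\zeta,\ \nabla_2\zeta,\ L\nabla_1\nabla_2\zeta).$$
The components of the stationary field $V$ have spectral densities at most $C(1+L^2|k|^2)(1+m|k|)^{-6}$. So the covariance operator of $V$ has norm at most $C$, and $\mathbb E|V(x)|^2\le Cm^{-2}$.

Therefore $\sum_{z\in S}\|V\|_{\ell^2(B_z(7))}$ has mean at most $C|S|$. Since the boxes have bounded overlap, it is a $C\sqrt{|S|}$-Lipschitz function of a standard Gaussian vector. The claim follows from Gaussian concentration. $\square$

The next lemma is a version of the greedy lattice animal bound of [7, 17].

**Lemma 3.3.** *Let $(U_z)_{z\in\mathbb Z^2}$ be nonnegative random variables. Suppose that $\mathbb Z^2$ is partitioned into $b$ classes, and that*
$$\mathbb P[U_z>t\text{ for all }z\in S]\le p(t)^{|S|}$$
*for every finite set $S$ contained in one class. Let $t_0\ge0$ and $a=b\int_{t_0}^\infty p(t)^{1/4}dt$. There are an absolute constant $C$ and a random variable $\Xi\ge0$ with $\mathbb E\Xi\le2a$ such that*
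$$\sum_{z\in A}U_z\le(t_0+Ca)|A|+\Xi\qquad\text{for all animals }A.$$

*Proof.* Fix $t$ and a class. We may assume $0<p=p(t)\le1$. Let $N(A)$ count the sites of $A$ in this class with $U_z>t$.

Suppose that $N(A)=k>Cp^{1/4}|A|$. A tour of a spanning tree of $A$ orders these $k$ sites into a sequence which, starting from $0$, has total $\ell^1$-length at most $2|A|\le kr$. Here $r=2/(Cp^{1/4})$, and necessarily $r\ge2$. The number of such sequences is at most
$$e^k\Big(\sum_xe^{-\|x\|_1/r}\Big)^k\le(C'r^2)^k.$$
For large $C$, the probability that such an animal exists is thus at most $(C'r^2p)^k\le(\sqrt p/2)^k$. Consequently,
$$\mathbb E\sup_A\big(N(A)-Cp^{1/4}|A|\big)^+\le\sum_kk(\sqrt p/2)^k\le2p^{1/4}.$$
Sum over the classes and integrate over $t\ge t_0$. $\square$

Define
$$\Lambda_z=e^{2\gamma\omega_z+14K}\max_{|z'-z|\le4}\rho_{z'},\qquad Y_z=\sum_{j\ge0}e^{Kj}\Lambda_{z+je_1}\frac{w_z}{w_{z+je_1}},$$
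$$W_z=\sum_{x\in Q_z}\mu(x)\sum_{j\ge0}\frac1{\mathsf c(x+je_1,x+(j+1)e_1)}.$$
Note that $1\le\Lambda_z\le Y_z$. On the edges of $B_z(7)$,
$$\big|\ln\big(\mathsf c/(w_z\mathsf c^\varphi)\big)\big|\le2\gamma\omega_z+14K.\tag{3.2}$$
By Rayleigh monotonicity, $W_z$ bounds the quenched expected time spent in $Q_z$, from any starting point.

**Lemma 3.4.** *Given $\varepsilon>0$, let $J$ be large enough. There is $K_0=K_0(\gamma,J)\ge1$ such that the following holds. For some $a=Cm^\varepsilon\ge1$ and some $\Xi\ge0$ with $\mathbb E\Xi\le a$, all animals $A$ satisfy*
$$\sum_{z\in A}\Lambda_z\le a|A|+\Xi,\qquad\text{and, if }K\ge K_0,\qquad\sum_{z\in A}Y_z^2\le a|A|+\Xi.$$
*If $K\ge K_0$, a bound of the same form holds for $\sum_{z\in A}W_z$, with a finite $a$ that may depend on $m$ and $\lambda$.*

*Proof.* Put $\hat\rho_z=\max_{|z'-z|\le4}\rho_{z'}$ and $\Omega_{z,j}=\sum_{i=0}^j\omega_{z+ie_1}$. The $j$th term of $Y_z$ is at most $Ce^{-Kj}\hat\rho_{z+je_1}e^{2\gamma\Omega_{z,j}}$. For $K\ge1$, the Cauchy–Schwarz inequality gives
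$$Y_z^2\le C\sum_{j\ge0}e^{-Kj}\big(\hat\rho_{z+je_1}^4+e^{8\gamma\Omega_{z,j}}\big).\tag{3.3}$$
For each $j$, apply Lemma 3.3 with $t_0=1$ to the two terms in parentheses.

* For the first term, the classes are the cosets of $15\mathbb Z^2$, on which the variables are independent. We take $p(t)=t^{-8}\mathbb E\hat\rho_0^{32}$ and use Lemma 3.1(c).
* For the second term, the classes are given by $z_1$ modulo $j+1$. Within a class the sums $\Omega_{z,j}$ involve disjoint sets of cells. Lemma 3.2 allows $p(t)=t^{-8}e^{C_2(j+1)}$, with $C_2=C_2(\gamma,J)$.

The resulting series in $j$ converges when $K\ge K_0:=C_2+1$. This proves the bound for $Y_z^2$. The bound for $\Lambda_z$ uses only the term $j=0$, so it needs no condition on $K$.

Finally, let $\Phi_z=\exp(2\gamma\max_{B_z(1)}|\varphi|)$. Then
$$W_z\le C(m,\lambda)\sum_je^{-2Kj}\Phi_z\Phi_{z+je_1}e^{4\gamma\Omega_{z,j}}.$$
So $W_z$ satisfies (3.3) with $\Phi_z^4+\Phi_{z+je_1}^4$ in place of $\hat\rho^4_{z+je_1}$, and the same argument applies. $\square$

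For $n\in\mathbb Z$, let $\Psi^n$ equal $\eta$ on $\{x_1\le n\}$. For $x_1>n$, let $\Psi^n(x)$ be the average of $\eta$ under the hitting distribution of the line $\{x_1=n\}$ for simple random walk from $x$. By the Markov property of the free field, $\eta-\Psi^n$ is a free field on $\{x_1>n\}$ with zero boundary values, independent of the increments of $\eta$ in $\{x_1\le n\}$. Write $|\nabla\Psi|^2(x)=\sum_{y\sim x}(\Psi(y)-\Psi(x))^2$.

**Lemma 3.5.** *Let $y=0$ or $y_1\ge1$. Put $b=1+y_1$ and $U^y_x=|\nabla\Psi^{x_1}|^2(x+y)$. Then $\mathbb EU_x^y\le Cb^{-2}$, and every random animal $A$ satisfies*
$$\mathbf E\sum_{x\in A}U^y_x\le Cb^{-3/2}\,\mathbf E|A|.$$

*Proof.* Harmonic extension to distance $r$ from a vertical line is the Fourier multiplier $\varrho(k_2)^r$, where $\varrho\le1$ solves $\varrho+1/\varrho=4-2\cos k_2$. We have $1-C|k_2|\le\varrho\le e^{-c|k_2|}$.

Each of the four differences in $U_x^y$ is a stationary Gaussian field $\Theta_x$. If $y=0$, its spectral density $S$ is bounded. If $y_1\ge1$, then
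$$S(k)\le Ce^{-cb|k_2|}\frac{k_2^2}{k_1^2+k_2^2}.$$
On a coset of $b\mathbb Z^2$, the covariance operator of $\Theta$ therefore has norm at most
$$\sup_k\ b^{-2}\sum_{j\in\{0,\dots,b-1\}^2}S(k+2\pi j/b)\le Cb^{-2}.$$
Indeed, summing over the first frequency leaves $C(1+b|k_2|)e^{-cb|k_2|}$, whose sum over the second is bounded.

It follows that $\mathbb E\exp(cb^2\sum_{x\in S'}\Theta_x^2)\le2^{|S'|}$ for every finite subset $S'$ of a coset. Apply Lemma 3.3 with $b^2$ classes, $p(t)=2e^{-cb^2t}$ and $t_0=b^{-3/2}$. $\square$

## 4. Proof of Theorem 1.1

### 4.1. Estimates in a fixed environment

Let $D$ be a finite rectangle and $o\in D$ the starting point. Let $d$ be the least positive integer with $o+de_1\notin D$. Put $g=G(o,\cdot)$, and define
$$A=\{z:X\text{ visits }B_z(3)\text{ before }\tau\},\qquad H_z=P^o_\eta[z\in A],\qquad g_z=\max_{B_z(5)}g.$$
The set $A$ is connected and lies in $\mathcal Z=\{z:B_z(5)\cap D\ne\emptyset\}$. Let $M$ be the maximum of $|\varphi|+|\zeta|$ within distance $5L$ of $D$. Set
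$$s=\Big(\sum_{z\in\mathcal Z}w_z\Big)^{-1},\qquad u=\sqrt{g+s}-\sqrt s,\qquad I_z=\mathcal E_{B_z(6)}(u).$$

The inequality $(\sqrt t-\sqrt{t'})^2\le\frac14(t-t')\ln(t/t')$ and (G1) give
$$4\mathcal E(u)\le\mathcal E\big(g,\ln(1+g/s)\big)=\ln(1+g(o)/s).$$
Moreover, $g(o)$ is at most the resistance of the segment from $o$ to $o+de_1$, so $g(o)\le de^{2\gamma M-2\lambda o_1}$. We obtain the energy bound
$$\sum_zI_z\le C\mathcal I,\qquad\mathcal I:=\lambda d+M+\ln(2d|\mathcal Z|).\tag{4.1}$$

Next let $f$ be a nondecreasing function of $G(x,\cdot)$. Suppose that $|z'-z|\le4$ and $x\notin B_{z'}(2)$. By (G3), the oscillation of $f$ on $B_{z'}(1)$ is at most its oscillation on the circuit of Lemma 3.1(a). Taking $\ell=|\nabla f|$ and using (3.2), we get a discrete Courant–Lebesgue estimate:
$$\big(\operatorname{osc}_{B_{z'}(1)}f\big)^2\le\frac{\Lambda_z}{w_z}\,\mathcal E_{B_{z'}(2)}(f).\tag{4.2}$$

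The function $\chi=\max_{|z'-z|\le2}\chi_{z'}$ equals $1$ on $B_z(3)$ and vanishes outside $B_z(4)$. It satisfies $\mathcal E(\chi)\le C\Lambda_zw_z$.

Call $z$ *far* if $o\notin B_z(7)$. For far $z$,
$$\big(\operatorname{osc}_{B_z(5)}u\big)^2\le C\Lambda_zI_z/w_z,\qquad H_z\le C\Lambda_zw_zg_z.\tag{4.3}$$
The first bound follows from (4.2). For the second, decompose the path at its last visit to $B_z(4)^c$ before it hits $B_z(3)$. This bounds $H_z$ by $g_z$ times the effective conductance between these two sets, which is at most $\mathcal E(\chi)$.

**Lemma 4.1.** *Let $J,K_0,a,\Xi$ be as in Lemma 3.4, and let $K\ge K_0$. Suppose that $D=(-n,n)\times(-N,N)$ with $L\le n\le N\le n^2$, and that $|o|<n$. Then*
$$E^o_\eta|A|\le Ca(\lambda n+\ln n+M)+\Xi.$$

*Proof.* For all but $Cn/L\le C\lambda n$ cells $z\in\mathcal Z$, every $z+je_1$ with $j\ge0$ is far. Consider such a cell. Since $u$ vanishes outside $D$, its maximum on $B_z(5)$ is at most the sum of its oscillations on the boxes $B_{z+je_1}(5)$. By (4.3) and the Cauchy–Schwarz inequality,
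$$w_z\max_{B_z(5)}u^2\le CY_z\sum_{j\ge0}e^{-Kj}I_{z+je_1}.$$
As $g\le2u^2+s$, the second bound in (4.3) gives
$$H_zY_z^{-2}\le C\sum_{j\ge0}e^{-Kj}I_{z+je_1}+Cw_zs.$$
Summing over $z$ and using (4.1), we get $E^o_\eta\sum_{z\in A}Y_z^{-2}\le C(\lambda n+\ln n+M)$.

Adding at most $C\lambda n$ cells turns $A$ into an animal. Since $1\le Y_z^2/(2a)+2a/Y_z^2$, Lemma 3.4 yields
$$|A|\le\tfrac12\big(|A|+C\lambda n+\Xi\big)+2a\sum_{z\in A}Y_z^{-2}.$$
Rearrange and take expectations. $\square$

In the setting of this lemma, $\mathbb EM\le C\ln n$ by (2.1). Applying Lemma 3.4 once more, we obtain for $o=0$
$$\mathbf E|A|\le Cm^\varepsilon(\lambda n+\ln n),\qquad\mathbf E\sum_{z\in A}Y_z^2\le Cm^{2\varepsilon}(\lambda n+\ln n).\tag{4.4}$$
For any fixed $\lambda>0$ we can choose $m$ so that $K\ge K_0$. Since $E^o_\eta\tau\le E^o_\eta\sum_{z\in A}W_z$, we then have
$$\max_{|o|<n}E^o_\eta\tau\le C_\lambda n+\Xi_n,\qquad\mathbb E\Xi_n\le C_\lambda\ln n,\tag{4.5}$$
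for some $\Xi_n\ge0$ depending only on the environment.

A *modification at $z$* is an arbitrary change of the conductances, keeping them positive, on edges contained in $\{|x-Lz|<2L\}$. A prime marks quantities computed after the change. Let $\mathcal R_z=\{3L\le|x-Lz|\le5L\}$. This ring is the union of the boxes $B_{z'}(1)$ with $|z'-z|=4$.

**Lemma 4.2.** *For every modification at $z$ and every $x\in Q_z\cap D$,*
$$\max_{\mathcal R_z}G'(x,\cdot)\le CY_z/w_z.\tag{4.6}$$
*If moreover $z$ is far and $B_z(5)\subset D$, then, for a constant $C\ge1$,*
$$w_z\,g'(x)\ge\Gamma_z:=\frac{H_z}{C\Lambda_z}-w_zs-C\Lambda_z^3I_z.\tag{4.7}$$

Both right-hand sides refer to the original environment.

*Proof.* Let $h=G'(x,\cdot)$. The modification does not affect $B_{z'}(2)$ when $|z'-z|\ge4$. So (4.2) applies to nondecreasing functions of $h$ in these boxes.

Let $b=\max_{\mathcal R_z}h$. By (G2), $\mathcal E'(h\wedge b)\le b$. Add the oscillations of $h\wedge b$ over the boxes forming $\mathcal R_z$ and over the boxes $B_{z+je_1}(1)$, $j\ge5$, which eventually leave $D$. By (4.2) and the Cauchy–Schwarz inequality, $b\le C(bY_z/w_z)^{1/2}$. This is (4.6).

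Now let $b_0=\min_{\mathcal R_z}h$ and $b_1=\operatorname{osc}_{\mathcal R_z}h$. Apply the same argument to $(h-b_0)^+\wedge b_1$, using only the boxes of the ring. It gives $b_1\le C(b_1\Lambda_z/w_z)^{1/2}$. Together with (G2), this shows that
$$\mathcal E_{\mathcal R_z}(h)\le b_1\le C\Lambda_z/w_z.\tag{4.8}$$

Put $f=g-g_z$. The function $g-\chi f$ vanishes outside $D$. It equals $g_z$ on $B_z(3)$, so its gradient vanishes on all modified edges. Applying (G1) in both networks, we find
$$\mathcal E(h,g-\chi f)=g_z,\qquad\mathcal E(h,g)=h(o)=g'(x),\qquad\mathcal E\big(f,\chi(h-b_0)\big)=0.$$
Write a bar for the average over the two ends of an edge. The discrete product rule gives
$$g'(x)-g_z=\mathcal E(h,\chi f)-\mathcal E\big(f,\chi(h-b_0)\big)=\sum_e\mathsf c\,\nabla\chi\,\big(\bar f\,\nabla h-(\bar h-b_0)\nabla g\big).$$
Only edges in $\mathcal R_z$ contribute to this sum.

On $B_z(5)$, differences of $g$ are at most $2\sqrt{g_z+s}$ times the corresponding differences of $u$. By (4.3),
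$$\max_{\mathcal R_z}f^2\le C(g_z+s)\Lambda_zI_z/w_z,\qquad\mathcal E_{\mathcal R_z}(g)\le4(g_z+s)I_z.$$
Combine these bounds with (4.8) and $\mathcal E(\chi)\le C\Lambda_zw_z$. The Cauchy–Schwarz inequality yields
$$|g'(x)-g_z|\le C\big((g_z+s)\Lambda_z^3I_z/w_z\big)^{1/2}\le\tfrac12(g_z+s)+C\Lambda_z^3I_z/w_z.$$
The second bound in (4.3) now gives (4.7). $\square$

### 4.2. Existence and positivity of the speed

In this subsection $\lambda$ is fixed, and constants may depend on it. For any $\xi:\mathbb Z^2\to\mathbb R$, let $P_\xi$ be the law of the walk from $0$ with $\eta$ replaced by $\xi$.

**Lemma 4.3.** *Given $b,\varepsilon>0$, there is $\delta>0$ such that, for all functions $\xi,\Psi$ and all events $F$,*
$$P_{\xi+\Psi}[F]\ge\delta\Big(P_\xi\Big[F,\ \sum_{k\ge0}|\nabla\Psi|^2(X_k)\le b\Big]-\varepsilon\Big).$$

*Proof.* Under $P_\xi$, the log-likelihood ratio of a step from $x$ has variance at most $C|\nabla\Psi|^2(x)$. By Hoeffding's lemma, its mean is at least $-C|\nabla\Psi|^2(x)$. Stop the sum of these ratios just before $\sum_k|\nabla\Psi|^2(X_k)$ exceeds $b$.

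By Chebyshev's inequality, at any fixed time the stopped sum is at least $-Cb-(Cb/\varepsilon)^{1/2}$ with probability at least $1-\varepsilon$. This proves the claim for events depending on finitely many steps. The general case follows by approximation. $\square$

**Step 1: progress to the right.** Use (4.5) with $N=n^2$, Markov's inequality, and the Borel–Cantelli lemma along dyadic $n$. Almost surely, for large $n$, the walk leaves $(-n,n)\times(-n^2,n^2)$ by time $n^{1.05}$. It must do so through a vertical side. Hence $\max_{j\le k}|X_j\cdot e_1|\ge k^{0.95}$ for large $k$.

Almost surely $|\eta|\le k^{1/4}$ on $B(k+1)$ for large $k$. So (2.5) shows that, for large $k$, the walk does not backtrack by $\sqrt k$ before time $k$. Therefore
$$X_k\cdot e_1\ge k^{0.9}\quad\text{for all large }k,\qquad\mathbf P\text{-a.s.}\tag{4.9}$$
In particular, the exit is eventually through the right side. By (4.5),
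$$\mathbf P[T_n\le Cn]\ge\tfrac12\quad\text{for large }n.\tag{4.10}$$

**Step 2: a reference walk.** Let $\eta^*=\eta-\Psi^0$ and $P^*=\mathbb EP_{\eta^*}$. Define
$$\mathcal G_j=\{X_k\cdot e_1\ge k^{0.9}/j\text{ for all }k\ge1\},\qquad\mathcal G=\bigcup_j\mathcal G_j.$$
On $\mathcal G_j$, the sum $\sum_k(1+X_k\cdot e_1)^{-3/2}$ is bounded by a constant depending on $j$.

Let $F$ be an event that is unaffected when an initial segment of the path is replaced by another with the same endpoints. We claim that
$$\mathbf P[F]>0\quad\Longrightarrow\quad P^*[F\cap\mathcal G]>0.\tag{4.11}$$

By (4.9), there are $k\ge1$ and $x$ such that, with positive probability, $F$ occurs, $X_k=x$, and $X_i\cdot e_1\ge i^{0.9}$ for all $i\ge k$. Replace the first $k$ steps by a fixed path to $x$ that stays in $\{x_1\ge1\}$ after time $0$. This shows that $\mathbf P[F\cap\mathcal G]>0$.

By Lemma 3.5 and Gaussian tails, almost surely $|\nabla\Psi^0|^2(y)\le y_1^{-3/2}$ for all but finitely many $y$ with $y_1\ge1$ and $|y|\le y_1^2$. Thus $\sum_k|\nabla\Psi^0|^2(X_k)<\infty$ on $\mathcal G$. Lemma 4.3 with $\xi=\eta$ and $\Psi=-\Psi^0$ gives (4.11). In particular, $P^*[\mathcal G]>0$.

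**Step 3: marked times.** Fix $j$ with $P^*[\mathcal G_j]>0$, and put $\nu=P^*[\,\cdot\cap\mathcal G_j]$. Let $\nu_y=\sum_k\nu[X_k=y]$, so that $\sum_y\nu_y(1+y_1)^{-3/2}<\infty$. Mark the time $T_n$ if
$$\sum_y\nu_y\,U^y_{X_{T_n}}\le b.$$

Apply Lemma 3.5 to the range of the walk up to time $N$. The expected number of unmarked times $T_n\le N$ is at most $CN/b$. By (4.10), we can therefore fix $b$ so that the expected number of marked times up to $N$ is at least $cN$ for large $N$.

Condition on the walk up to $T_n$ and on the increments of $\eta$ in $\{x_1\le n\}$. This determines whether $T_n$ is marked. Up to a constant, the field seen from $X_{T_n}$ is $\Psi^n(X_{T_n}+\cdot)$ plus an independent copy of $\eta^*$. By Markov's inequality under $\nu$ and Lemma 4.3, for each $\varepsilon>0$ there is $\delta>0$ such that, if $T_n$ is marked,
$$\mathbf P[\text{the future increments lie in }F\mid\text{the past}]\ge\delta(\nu[F]-2\varepsilon)\quad\text{for all }F.\tag{4.12}$$

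**Step 4: the ergodic theorem.** View the sequence of increments and marks from a uniformly chosen time in $[0,N]$. By compactness, a subsequence of these laws converges to the law $\mathbf Q$ of a stationary two-sided sequence. Under $\mathbf Q$, time $0$ is marked with positive probability.

By (4.12), if $E$ is an event about past increments and $F$ an event about future increments, then
$$\mathbf Q[E,\ 0\text{ marked},\ F]\ge\delta(\nu[F]-2\varepsilon)\,\mathbf Q[E,\ 0\text{ marked}].\tag{4.13}$$
This holds first for cylinder events, and then for all events by approximation.

By Birkhoff's theorem, the forward and backward averages of the increments converge $\mathbf Q$-a.s. to the same random vector. Choose $\mathbf v$ in the support of its law given that $0$ is marked. For $r>0$, let $E$ be the event that the backward limit lies within $r$ of $\mathbf v$. Let $F$ be the event that the forward averages have no limit within $r$ of $\mathbf v$. The left side of (4.13) vanishes, so $\nu[F]\le2\varepsilon$. Since $\varepsilon$ and $r$ are arbitrary, $X_k/k\to\mathbf v$ holds $\nu$-a.e.

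The sets $\mathcal G_j$ increase, so $\mathbf v$ does not depend on $j$. By (4.11), $X_k/k\to\mathbf v$ holds $\mathbf P$-a.s. Reflection symmetry gives $\mathbf v=ve_1$, and (4.10) gives $v>0$.

### 4.3. The exponent

Let $\tau_n$ be the exit time of $(-n,n)^2$. Then $\tau_n/n\to1/v$ almost surely. On $\{\Xi_n\le n\}$, (4.5) and the Markov property give $E^0_\eta\tau_n^2\le C_\lambda n^2$. Also, $\mathbf E[\tau_n;\Xi_n>n]\le C_\lambda\ln n$. So $\tau_n/n$ is uniformly integrable, and
$$\frac1v=\lim_{n\to\infty}\frac{\mathbf E\tau_n}n.\tag{4.14}$$

Fix a small $\varepsilon>0$, and take $J,K_0$ from Lemma 3.4. If $x\in Q_z$ and $y\sim x$, the shift (2.4) with $Z=q\gamma(\varphi_x+\varphi_y)$ is a modification at $z$. When $z$ is far, this shift does not change $H_z$.

**Upper bound on the time.** Choose $m=\lceil K_0/(10J\lambda)\rceil$, so that $K_0\le K\le2K_0$ for small $\lambda$. Take $D$ as in Lemma 4.1 and $o=0$. Let $\tau^{\rm far}$ be the time spent in far cells before leaving $D$.

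Let $0<q\le1$, let $z$ be far, and let $x\in Q_z\cap D$. Apply the strong Markov property on entering $B_z(3)$, and then Jensen's inequality. The quenched $q$th moment of the number of visits to $x$ is at most
$$H_z\sum_{y\sim x}\Big(\mathsf c(x,y)\max_{\mathcal R_z}G(x,\cdot)\Big)^q.$$
Apply (2.4) to each term, conditionally on $\zeta$. By (2.2), (3.2) and (4.6), its expectation is at most $Cm^{\kappa q^2}\mathbb E[H_zY_z^2]$. Sum over $x$, using the subadditivity of $t\mapsto t^q$ and (4.4). This gives
$$\mathbf E(\tau^{\rm far})^q\le Cm^{2+\kappa q^2+2\varepsilon}(\lambda n+\ln n).\tag{4.15}$$
The mean time spent in the other cells is at most $\sum_{|z|\le7}\mathbb EW_z$, which is finite and independent of $n$. Taking $q=1$ and using (4.14), we get
$$1/v\le C\lambda^{-1-\kappa-2\varepsilon}.$$

**Lower bound on the time.** Now choose $m=\lfloor\lambda^{-1+5\varepsilon}\rfloor$, so that $K\le1$ for small $\lambda$. Take $D=(-n,n)^2$ and $o=0$. The sums below run over the far cells with $B_z(5)\subset D$. By (2.4), (2.2), (3.2) and (4.7),
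$$\mathbf E\tau_n\ge\sum_z\sum_{x\in Q_z}\mathbb E[\mathsf c(x,x+e_1)g(x)]\ge cm^{2+\kappa}\,\mathbb E\sum_z\frac{\Gamma_z^+}{\Lambda_z}\ge\frac{cm^{2+\kappa}}{2a}\,\mathbb E\sum_{z:\Lambda_z\le2a}\Gamma_z.$$

Let $A'$ be the set of $z$ for which $B_z(3)$ is visited before the walk leaves $(-n/2,n/2)^2$. This is an animal with at least $n/(2L)$ cells. By Lemma 3.4, at most $|A'|/2+\Xi$ of them have $\Lambda_z>2a$. Hence, for large $n$,
$$\sum_{z:\Lambda_z\le2a}H_z\ge\frac n{4L}-\Xi-C.$$
Moreover, $\sum_zw_zs\le1$, and (4.1) gives $\mathbb E\sum_zI_z\le C(\lambda n+\ln n)$. Letting $n\to\infty$, we obtain
$$\frac1v\ge\frac{cm^{2+\kappa}}a\Big(\frac1{Cam}-Ca^3\lambda\Big).$$
Since $a=Cm^\varepsilon$, we have $a^4m\lambda\to0$ as $\lambda\to0$. So the first term dominates, and $1/v\ge cm^{1+\kappa-2\varepsilon}$ for small $\lambda$. Letting $\varepsilon\to0$ in both bounds proves Theorem 1.1. $\square$

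## 5. Proof of Theorem 1.2

In this section $n=\lceil\lambda^{-\beta}\rceil$ and $\lambda\to0$. We say *with high probability* when the $\mathbf P$-probability tends to $1$.

### 5.1. Upper bound

Take $D=(-n,n)\times(-n^2,n^2)$ and $m\asymp1/\lambda$ as in (4.15). Let $q=\min\{1,\sqrt{(1+\beta)/\kappa}\}$, so that $(1+\beta+\kappa q^2)/q=\theta$. By (4.15), $\tau^{\rm far}\le\lambda^{-\theta-3\varepsilon/q}$ with high probability.

The quenched mean time in the remaining cells is at most $g(0)\mu(B(8L))$. By (2.2), the sum of $\mathsf c^\varphi$ over the edges meeting $B(8L)$ has $q$th moment at most $Cm^{2+\kappa q^2}$. Together with Lemma 3.2, this gives $\mu(B(8L))\le\lambda^{-\theta}$ with high probability.

For $y=3Le_1$, (G2) and Dirichlet's principle bound $g(0)-g(y)$ by the resistance between $0$ and $y$. By Proposition 2.1 and (2.1), this resistance is at most $\lambda^{-\varepsilon}$ with high probability. Also $g(y)\le CY_0$ by (4.6), and $\mathbb EY_0^2\le Cm^\varepsilon$. Hence $\tau\le\lambda^{-\theta-4\varepsilon/q}$ with high probability.

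By (2.5) with $M=\ln^2n$, with high probability the walk does not backtrack by $\lambda^{-1}\ln^3n$ before $\tau$. This excludes an exit on the left. An exit through a horizontal side requires $|A|\ge n^2/L$, which has vanishing probability by (4.4). So $T_n=\tau$ with high probability. Since $\varepsilon$ is arbitrary, the upper bound follows.

We record a consequence for the lower bound. Fix $\delta\in(0,1)$, and put
$$d=\lceil1/\lambda\rceil,\qquad N=\lceil\lambda^{-1-\delta}\rceil,\qquad o^k=X_{T_{2kd}}\quad(0\le k<\lfloor n/2d\rfloor).$$
Let $\mathcal A_k$ be the event that $|o^k|\le n^2$ and that the walk stays within distance $N/2$ of $o^k$ during $[T_{2kd},T_{(2k+1)d}]$.

During an interval in which it goes farther, the walk meets at least $c\lambda^{-\delta}$ cells. By the backtracking bound, each cell is met in at most $C\ln^3n$ of these intervals. Using (4.4) with $\varepsilon=\delta/2$, we conclude that
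$$\text{the proportion of }k\text{ for which }\mathcal A_k\text{ fails tends to }0\text{ in probability.}\tag{5.1}$$
This statement does not refer to the decomposition of $\eta$, so we may now choose a different $m$.

### 5.2. Lower bound

Fix $q\in(0,1]$ with $\kappa q^2<1+\beta$. Choose $\varepsilon>0$ small, then $\delta$ small compared with $\varepsilon^2$, and then $J$ large. Put
$$m=\lfloor\lambda^{-1+\delta}\rfloor,\qquad\mathcal N=m^{2-\kappa q^2}.$$
Constants in exponents $O(\varepsilon)$ depend only on $\gamma$ and $\beta$.

Let $\mathcal W$ be the event that the following bounds hold for all cells and sites within $B(3n^2)$:
$$\Lambda_z\le\lambda^{-\delta/5},\qquad|\varphi_x|+|\zeta_x|\le\ln^2n,\qquad|\zeta_x-\zeta_y|\le\varepsilon\ln m\ \text{ if }|x-y|\le3d.$$
By Lemmas 3.1(c) and 3.2, (2.1) and union bounds, $\mathbb P[\mathcal W]\to1$.

Let $\mathcal F_k$ be generated by $\zeta$, by $\varphi$ on $\{x_1\le2kd\}$, and by the walk up to $T_{2kd}$. Call $k$ *good* if $\mathbf P[\mathcal W\cap\mathcal A_k\mid\mathcal F_k]\ge1/2$. By (5.1), the proportion of good $k$ tends to $1$ in probability.

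**Step 1: choosing a cell.** Fix a good $k$. Apply Section 4.1 with $o=o^k$ and $D=o+(-N,d)\times(-N,N)$. Consider the cells with $B_z(5)\subset D$ and $Lz_1\ge o_1+10L$. They are far, and there are at most $C\lambda^{-4\delta}$ of them.

On $\mathcal A_k$, the walk visits at least $c\lambda^{-\delta}$ of these cells. On $\mathcal W$, we have $\mathcal I\le C\ln^2n$. Thus, for small $\lambda$,
$$\mathbf E\Big[\mathbf 1_{\mathcal W}\sum_z\Gamma_z\ \Big|\ \mathcal F_k\Big]\ge c\lambda^{-4\delta/5}-1-C\lambda^{-3\delta/5}\ln^2n\ge1.$$
Since $\Gamma_z\le1$, there is an $\mathcal F_k$-measurable choice of $z$ among these cells such that
$$\mathbf P[\mathcal W,\ \Gamma_z\ge\lambda^{5\delta}\mid\mathcal F_k]\ge\lambda^{5\delta}.\tag{5.2}$$

**Step 2: planting a trap.** Call a site $y$ *thick* if $\varphi_y\ge2\gamma q\operatorname{Var}\varphi_0-\varepsilon\ln m$. Given $x\in Q_z$, let $\varphi'$ be the shift (2.4) with $Z=2\gamma q\varphi_x$. Consider three conditions on the unshifted field:

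1. $|\varphi_x|$ and $|\varphi_{x+e_1}|$ are at most $\varepsilon\ln m$.
2. For $0\le i\le d/m$, the $\mathsf c^\varphi$-resistance between $x+ime_1$ and $x+(i+1)me_1$ in $x+ime_1+B(m)$ is at most $m^\varepsilon$.
3. At most $s_*:=m^{(4\gamma+2)\varepsilon}(1\vee\mathcal N)$ sites of $Q_z$ are thick for $\varphi'$.

They involve only values of $\varphi$ at distance at least $3m$ from $\{x_1\le2kd\}$, so conditioning on $\mathcal F_k$ does not change their probabilities. The first two fail with probability at most $m^{-c\varepsilon^2}$, where $c=c(\gamma)$, by (2.1) and (2.3).

For the third, let $\bar\varphi_r$ be the average of $\varphi$ over $x+B(r)$, for dyadic $r\le2L$. Outside an event of probability $m^{-c\varepsilon^2}$, all these averages have modulus at most $\varepsilon\ln m$. In that case, by (2.1), a site $y$ with $r/2<|y-x|\le r$ can be thick for $\varphi'$ only if
$$\varphi_y-\bar\varphi_r\ge\frac{4\gamma q}\pi\ln r-2\varepsilon\ln m-C.$$
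The left side has variance at most $\frac2\pi\ln r+C$. The exponential Chebyshev inequality with parameter $2\gamma q$ bounds the probability of this event by $Cr^{-\kappa q^2}m^{4\gamma\varepsilon}$. Sum over $y$ and $r$, and apply Markov's inequality. Condition 3 also fails with probability at most $m^{-c\varepsilon^2}$.

As $\delta$ is small compared with $\varepsilon^2$, the three conditions and the event in (5.2) hold together with conditional probability at least $\lambda^{5\delta}/2$. On this event $x$ is thick for $\varphi'$, and
$$\mu'(x)\ge w_zm^{2\kappa q-O(\varepsilon)},\qquad\lambda^{5\delta}\le w_zg'(x)\le w_zG'(x,x)\le m^{O(\varepsilon)}.$$
The lower bound on $g'(x)$ is (4.7). For the last inequality, note that $\varphi'\ge\varphi-C$ by (2.1), and add the resistances in condition 2, which join $x$ to $D^c$.

In the shifted environment, the walk therefore hits $x$ before leaving $D$ with probability $g'(x)/G'(x,x)\ge m^{-O(\varepsilon)}$. The number of visits is then geometric, with mean $\mu'(x)G'(x,x)$. This mean is at least $2t$ for a deterministic $t=m^{2\kappa q-O(\varepsilon)}$. So $x$ is visited at least $t$ times with probability at least $m^{-O(\varepsilon)}$.

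**Step 3: counting traps.** Return to the original field. For good $k$, let $S_k$ be the number of thick sites of $Q_z$ visited at least $t$ times between $T_{2kd}$ and the next exit from $D$. Set $S_k=0$ if $k$ is not good or if $Q_z$ has more than $s_*$ thick sites. Then $S_k\le s_*$, and $S_k$ is $\mathcal F_{k+1}$-measurable.

The shift vanishes on $\{x_1\le2kd\}$, so (2.4) holds conditionally on $\mathcal F_k$. Under condition 1,
$$e^{-Z}/\mathbb Ee^Z\ge cm^{-\kappa q^2-2\gamma\varepsilon}.$$
Summing the estimate of Step 2 over $x\in Q_z$, we obtain, for good $k$,
$$\mathbf E[S_k\mid\mathcal F_k]\ge m^{-O(\varepsilon)}\mathcal N=:ps_*,\qquad p=m^{-O(\varepsilon)}(1\wedge\mathcal N).$$
Since $e^{-r}\le1-r/2$ on $[0,1]$, successive conditioning gives
$$\mathbf E\exp\Big\{-\sum_k\frac{S_k}{s_*}+\frac p2\,\#\{k\text{ good}\}\Big\}\le1.$$

Because $\beta>1$ and $\kappa q^2<1+\beta$, we have $p\lambda n\to\infty$ when $\varepsilon$ is small. So, with high probability, $\sum_kS_k\ge cps_*\lambda n>0$. On this event some site is visited at least $t$ times before $T_n$, and
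$$T_n\ge t\sum_kS_k\ge\lambda^{-(1+\beta+2\kappa q-\kappa q^2)+O(\varepsilon)}.$$

Let $\varepsilon\to0$, and then let $q$ increase to $\min\{1,\sqrt{(1+\beta)/\kappa}\}$. The quantity $1+\beta+2\kappa q-\kappa q^2$ tends to $\theta$. If $\kappa\ge1+\beta$, so does the exponent $2\kappa q$ of $t$. Together with Section 5.1, this proves both assertions of Theorem 1.2. $\square$
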